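\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsmath}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{claim}{Claim}
\newtheorem*{theoremA}{Theorem~A}
\newtheorem*{theoremB}{Theorem~B}
\newtheorem*{theoremC}{Theorem~C}

\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}

\numberwithin{equation}{section}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\rank}{rank}
\def\kk{\Bbbk}
\def\Q{{\mathbb Q}}
\def\m{{\mathfrak m}}
\def\eps{\varepsilon}
\def\ot{\otimes}
\def\D{{\rm D}}

\title{The elliptic-hyperbolic dichotomy for maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

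\begin{document}

\begin{abstract}
We prove that the relative rational homotopy groups of an arbitrary map of
simply connected finite complexes either vanish in high degrees or grow
exponentially. The same method gives this dichotomy for the Andr\'e-Quillen
homology of an arbitrary homomorphism of noetherian rings, with coefficients
in a residue field of characteristic zero.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Our goal is to extend the elliptic-hyperbolic dichotomy from spaces to maps.
The dichotomy for \emph{spaces} is the theorem of F\'elix, Halperin and
Thomas \cite{FHT82} that the rational homotopy of a simply connected finite
complex is either finite dimensional or of exponential growth. It has a
well-known counterpart for the deviations of a local ring, see \cite{IFR}.
In both settings one may ask whether the \emph{difference} between two such
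objects, measured along a map, obeys the same law. For a map $f:X\to Y$ this
difference consists of the relative homotopy groups, and for a homomorphism
$R\to S$ of the Andr\'e-Quillen homology. We show that, in characteristic
zero, the answer is always affirmative.

The relative statement does not follow from the absolute one, nor from its
refinements such as \cite{FHT09}, since two exponentially large graded spaces
may be joined by a map with a tiny kernel and cokernel. Neither can one apply
the absolute theorem to the homotopy fibre, whose Lusternik-Schnirelmann
category is usually infinite. The relative problem in fact behaves
differently. The absolute dichotomy holds for all spaces of finite type and
finite category, but the relative one \emph{fails} for maps between such
spaces. Moreover, even for finite complexes the cokernel of the map induced
on rational homotopy may be infinite dimensional and of dimension at most one
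in each degree. Examples of both phenomena are given at the end of
Section~\ref{sec:proofs}.

The known relative results assume a finiteness property of the fibre. Avramov
\cite[\S3]{Av99}, continuing his work with Halperin \cite{AH}, treated local
homomorphisms of finite flat dimension. The most general statement of which
we are aware is due to Avramov and Iyengar \cite[\S5]{AI}; it covers
homomorphisms of finite weak category, among them the almost small ones. In
topology, the mapping theorem of \cite{FH} reduces to the absolute case those
maps which are surjective on rational homotopy in high degrees. Maps that are
elliptic or hyperbolic with respect to the kernel or the cokernel were
introduced by Yamaguchi and Yokura \cite{YY}. For a general map of finite
complexes, or of local rings, we know of no earlier result that excludes even
a bounded sequence of relative ranks with infinitely many non-zero terms.

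Our proof deals with the kernel and the cokernel in turn. The kernel is an
ideal in a Lie algebra of finite depth, and we show that such an ideal is
finite dimensional or grows exponentially. Here we start from the theorem of
\cite{poly} which rules out polynomial growth, and we use the device of
op.~cit.\ of letting a finite dimensional quotient act on the homology of the
corresponding ideal. When the kernel is finite dimensional we study the
cokernel through minimal models. Two counting arguments show that it either
grows exponentially or is extremely sparse. A third argument, which needs the
finiteness of $X$ in full, excludes the sparse case.

The pattern of the counting arguments, in which long products must be killed
by later generators, goes back to \cite{FHT82}. Tensor powers of a minimal
complex, which we use in Section~\ref{sec:modules}, are played against the
boundedness of Koszul homology also in \cite{TP}. For other recent work on the
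growth of Betti and Bass numbers of modules see \cite{Kimura,Bass}; we do not
use the results of these three papers.

\subsection*{Notation and conventions}
We work over a field $\kk$ of characteristic zero, which is $\Q$ whenever
spaces are involved. Graded vector spaces are non-negatively graded and of
finite type unless they arise as graded duals, which we denote by $(-)^\vee$.
The degree of $x$ is $|x|$, and $\Lambda V$ is the free graded commutative
algebra on $V$, with $\Lambda^jV$ its part of word length $j$. Graded Lie
algebras are concentrated in positive degrees.

A sequence $(a_n)$ of non-negative integers is \emph{polynomially bounded} if
$a_n\leq K(n+1)^K$ for some constant $K$. It \emph{grows exponentially} if
there is $\gamma>1$ such that
\[
\sum_{j\leq n}a_j\geq\gamma^n\quad\text{for all sufficiently large }n.
\]
We apply these terms to a graded space $V$ through the sequence $\dim V_n$.

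To treat spaces and rings together, we fix a sign $\eps=\pm1$ and let the
differentials of dg algebras and dg modules have degree $\eps$. In both cases
degrees are written as subscripts and we speak of cycles, boundaries and
homology. A \emph{minimal algebra} is a commutative dg algebra
$A=(\Lambda V,d)$ with $dV\subset\Lambda^{\geq2}V$, where $V=V_{\geq2}$ if
$\eps=+1$ and $V=V_{\geq1}$ if $\eps=-1$. Thus $dv$ involves only generators
of degree less than $|v|$. We put $\m_A:=\Lambda^{\geq1}V$. A morphism
$\varphi:\Lambda V\to\Lambda V'$ induces a map $Q\varphi:V\to V'$ of
indecomposables. Minimal Sullivan models of simply connected spaces of finite
type are the minimal algebras with $\eps=+1$, and $Q\varphi$ is then dual to
the map of rational homotopy groups, see \cite{FHT}.

\section{Main results}
\label{sec:main}

For a map $f:X\to Y$ we denote by $\pi_n(Y,X)$ the homotopy groups of its
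mapping cylinder relative to $X$. Up to a shift, they are the homotopy groups
of the homotopy fibre.

\begin{theoremA}
Let $f:X\to Y$ be a map of simply connected spaces. Assume that $H^*(X;\Q)$ is
finite dimensional, and that $Y$ has rational homology of finite type and
finite rational category. Then $\pi_*(Y,X)\ot\Q$ is either finite dimensional
or grows exponentially.
\end{theoremA}

When $X$ is a point this is the classical dichotomy. The case of main interest
is the following.

\begin{corollary}
Let $f:X\to Y$ be a map of simply connected finite CW complexes. Then either
the groups $\pi_n(Y,X)$ are finite for all large $n$, or there is $\gamma>1$
such that $\sum_{j\leq n}\rank\pi_j(Y,X)\geq\gamma^n$ for all large $n$.
\end{corollary}

Let us turn to rings. We write $\D_n(S|R;-)$ for the Andr\'e-Quillen homology
of a commutative $R$-algebra $S$.

\begin{theoremB}
Let $R\to S$ be a homomorphism of commutative noetherian rings and
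$\mathfrak q$ a prime ideal of $S$ whose residue field $\kk$ has characteristic
zero. Then the numbers $\dim_\kk\D_n(S|R;\kk)$, $n\geq2$, either vanish for all
large $n$ or grow exponentially.
\end{theoremB}

If $S$ is essentially of finite type over $R$, these numbers are the ranks in
a minimal free resolution of the cotangent complex localized at
$\mathfrak q$. We thus get a numerical criterion for perfection.

\begin{corollary}
In the situation of Theorem~B, let $S$ be essentially of finite type over
$R$. If the Betti numbers of the cotangent complex at $\mathfrak q$ do not grow
exponentially, then its localization at $\mathfrak q$ is a perfect complex.
\end{corollary}

\begin{rem}
Theorem~B makes no assumption on the flat dimension of $S$ over $R$. It does
not say where the vanishing begins in the first alternative. That is the
subject of a conjecture of Quillen \cite[(5.6)]{Quillen} which we do not
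address.
\end{rem}

Both theorems are deduced from two algebraic statements. The first one
requires a substitute for finite category.

\begin{definition}
A minimal algebra $A$ is \emph{homotopy nilpotent} of order $p\geq2$ if the
inclusion $\m_A^p\hookrightarrow A$ is the zero morphism in the derived category
of dg $A$-modules.
\end{definition}

\begin{theoremC}
Let $\varphi:A\to B$ be a morphism of minimal algebras such that $A$ is homotopy
nilpotent and $H(B)$ is finite dimensional. If $\Coker Q\varphi$ is finite
dimensional, then $\Ker Q\varphi$ is either finite dimensional or grows
exponentially.
\end{theoremC}

Since models are contravariant, Theorem~C describes the cokernel of the map of
homotopy groups. The kernel is governed by the next result. Recall that the
\emph{depth} of a graded Lie algebra $L$ is the least $j$ for which
$\Ext^j_{UL}(\kk,UL)\neq0$.

\begin{theorem}
\label{thm:lie}
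Every ideal in a graded Lie algebra of finite depth is either finite
dimensional or grows exponentially.
\end{theorem}

Theorem~C is proved in Section~\ref{sec:C}, after the preparations made in
Sections~\ref{sec:modules}--\ref{sec:powers}. Theorem~\ref{thm:lie} is proved
in Section~\ref{sec:depth}, which is independent of Part~\ref{part:coker}.
Theorems~A and~B are derived in Section~\ref{sec:proofs}. Two elementary lemmas
on sequences of integers are postponed to the Appendix.

\vskip .5em
\noindent
{\bf Glossary of notation.}
\[
\def\arraystretch{1.2}
\begin{array}{rl}
\eps,&\mbox{the degree of the differentials,}\\
\m_A,&\mbox{the augmentation ideal of a minimal algebra $A$,}\\
Q\varphi,&\mbox{the map induced by $\varphi$ on indecomposables,}\\
W,&\mbox{the space of generators killed by a surjection $A\to B$,}\\
A_i,&\mbox{the quotient of $A$ by the first $i-1$ of these generators,}\\
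E_i,&\mbox{a model of $A_i$ which is free over $A$,}\\
UL,&\mbox{the universal enveloping algebra of a graded Lie algebra $L$.}
\end{array}
\]

\part{The cokernel}
\label{part:coker}

This part is devoted to Theorem~C.

\section{Minimal modules over homotopy nilpotent algebras}
\label{sec:modules}

We begin with the two sources of homotopy nilpotent algebras.

\begin{lemma}
\label{lem:nilp}
A minimal algebra $A$ is homotopy nilpotent if $H(A)$ is finite dimensional, or
if $A$ is the minimal model of a space of finite rational category.
\end{lemma}

\begin{proof}
Suppose that $H_n(A)=0$ for $n>N$, where $N\geq1$. Add to $A_{>N}$ a complement
of the cycles in $A_N$ if $\eps=+1$, and the boundaries in $A_N$ if $\eps=-1$.
The result is an acyclic dg ideal containing $\m_A^{N+1}$, which settles the
first case.

By \cite{FH}, see also \cite[\S29]{FHT}, a space has rational category less
than $p$ precisely when the projection $A\to A/\m_A^p$ of its minimal model has
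a homotopy retraction. The projection is then a split monomorphism in the
derived category of dg $A$-modules, so the map from its fibre $\m_A^p$ to $A$
is zero.
\end{proof}

A \emph{minimal module} over a minimal algebra $A$ is a dg module $M=A\ot N$,
free on a graded space $N$, with $dM\subset\m_AM$. For degree reasons
$dN_j\subset A\ot N_{<j}$, so $M$ is semifree. If $G$ is any dg $A$-module, the
filtration of $G\ot_AM$ by the subcomplexes $G\ot N_{\leq j}$ gives
\begin{equation}
\label{eq:size}
\dim H_n(G\ot_AM)\leq\sum_j\dim H_{n-j}(G)\cdot\dim N_j .
\end{equation}

\begin{lemma}
\label{lem:vanish}
Let $A$ be homotopy nilpotent of order $p$ and $M$ a semifree $A$-module. Then
each cycle in $\m_A^pM$ is a boundary in $M$.
\end{lemma}

\begin{proof}
The inclusion $\m_A^pM\hookrightarrow M$ is the derived tensor product of $M$
with the inclusion $\m_A^p\hookrightarrow A$.
\end{proof}

Here is our first counting argument.

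\begin{proposition}
\label{prop:modules}
Let $A$ be homotopy nilpotent and $M=A\ot N$ a minimal module with
$N_0\cong\kk$. If $H(M)$ is polynomially bounded, then $N$ is either
polynomially bounded or grows exponentially.
\end{proposition}

\begin{proof}
Let $A$ be homotopy nilpotent of order $p$, put $a_j:=\dim N_j$ and fix
$k\geq1$. Consider the submodule $M':=A\ot N_{<k}$, the quotient $M'':=M/M'$
and the minimal modules
\[
T_i:=(M')^{\ot i}\ot(M'')^{\ot(p-i)},\quad 0\leq i\leq p,
\]
where the tensor products are taken over $A$. For $1\leq i\leq p$ there is an
exact sequence
\[
0\to T_i\to G_i\to T_{i-1}\to0,\qquad
G_i:=(M')^{\ot(i-1)}\ot M\ot(M'')^{\ot(p-i)}.
\]
It splits as a sequence of graded modules, through the decomposition
$N=N_{<k}\oplus N_{\geq k}$. Its connecting homomorphism
$\partial_i:H(T_{i-1})\to H(T_i)$ is therefore induced by an $A$-linear map,
whose image lies in $\m_AT_i$ because $M$ is minimal. Hence
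$\partial_p\cdots\partial_1$ is induced by a map with image in $\m_A^pT_p$, and
it vanishes by Lemma~\ref{lem:vanish}. As the kernel of $\partial_i$ is the
image of $H(G_i)$, we obtain
\[
\dim H_{pk}(T_0)\leq\sum_{i=1}^p\dim H_{pk+(i-1)\eps}(G_i).
\]

The subspace $N_k^{\ot p}$ of $T_0$ consists of cycles, and it contains no
non-zero boundary since $T_0$ is minimal. So the left hand side is at least
$a_k^p$. Each $G_i$ is the tensor product of $M$ with a minimal module free on
a subspace of $N^{\ot(p-1)}$. By \eqref{eq:size} and the assumption on $H(M)$,
there is a constant $K$ independent of $k$ such that
\begin{equation}
\label{eq:recursion}
a_k^p\leq Kk^K\max\big\{a_{j_1}\cdots a_{j_{p-1}}\ \big|\
j_1,\ldots,j_{p-1}\geq0,\ j_1+\cdots+j_{p-1}\leq pk+p\big\}.
\end{equation}
The proposition now follows from Lemma~\ref{lem:growth1}.
\end{proof}

\section{Surjections of minimal algebras}
\label{sec:surj}

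Throughout this section $\psi:A=\Lambda V\to B=\Lambda V'$ is a surjective
morphism of minimal algebras. Lift $V'$ to $A$. Subtracting from each element
of a basis of $\Ker Q\psi$ a decomposable polynomial in these lifts, we obtain
a subspace $W\subset\Ker\psi$ isomorphic to $\Ker Q\psi$. Then
\[
A=\Lambda V'\ot\Lambda W
\]
as a graded algebra, and $\psi$ is the quotient by the ideal generated by $W$.
The subalgebra $\Lambda V'$ need not be closed under the differential.

Choose a basis $w_1,w_2,\ldots$ of $W$ with non-decreasing degrees. The element
$dw_i$ belongs to $\Ker\psi$ and involves only generators of degree less than
$|w_i|$, so it lies in the ideal $(w_1,\ldots,w_{i-1})$. Therefore
\[
A_i:=A/(w_1,\ldots,w_{i-1})
\]
is a minimal algebra in which $w_i$ is a cycle. Let $U$ be the graded space
with basis $u_1,u_2,\ldots$, where $|u_i|:=|w_i|-\eps\geq1$.

\begin{lemma}
\label{lem:model}
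There is a differential on $E:=A\ot\Lambda U$ extending that of $A$, with the
following properties.
\begin{itemize}
\item[(i)]
The element $du_i$ lies in $E_i:=A\ot\Lambda(u_1,\ldots,u_{i-1})$. The
$A$-algebra map $\pi_i:E_i\to A_i$ sending all $u_j$ to zero is a
quasi-isomorphism, and $\pi_i(du_i)=w_i$.
\item[(ii)]
The induced map $E\to B$ is a quasi-isomorphism.
\item[(iii)]
One has $dE\subset\m_AE$, so $E$ is a minimal $A$-module.
\end{itemize}
\end{lemma}

\begin{proof}
Assume that $E_i$ and $\pi_i$ have been constructed. A surjective
quasi-isomorphism is surjective on cycles, so we may take for $du_i$ a cycle
lifting $w_i$. The map $E_{i+1}\to A_i\ot\Lambda u_i$ is a quasi-isomorphism,
as one sees by filtering by powers of $u_i$. Its target is the total complex of
a resolution of $A_{i+1}$ by copies of $A_i$, namely the Koszul resolution if
$|w_i|$ is even and the periodic one if $|w_i|$ is odd. This proves (i), and
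(ii) follows by passing to the union.

For (iii) we use the classical fact that $\Tor^{\Lambda V}(\kk,\kk)$ is
isomorphic, as a graded space, to $\Lambda\bar V$, where $\bar V$ is a copy of
$V$ with degrees shifted by $-\eps$; see \cite[\S16]{FHT} for $\eps=+1$ and
\cite[\S\S6.3, 7.2]{IFR} for $\eps=-1$. Starting from $E\to B$, repeat the above
construction so as to kill also the generators of $B$. We get a semifree
resolution $E'=E\ot\Lambda U'$ of $\kk$ over $A$ with $U\oplus U'\cong\bar V$.
The complex $\kk\ot_AE'\cong\Lambda\bar V$ then has the same dimension as its
homology in each degree. So its differential is zero, and so is that of its
subcomplex $\kk\ot_AE$.
\end{proof}

Let us call a graded space $W$ \emph{sparse} if its odd part is finite
dimensional and $\dim W_{\leq n}=O(\log n)$. Our second counting argument gives

\begin{proposition}
\label{prop:sparse}
If $A$ is homotopy nilpotent and $H(B)$ is polynomially bounded, then $W$ either
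grows exponentially or is sparse.
\end{proposition}

\begin{proof}
Let $A$ be homotopy nilpotent of order $p$. Put $a_0:=1$ and $a_j:=\dim W_j$ for
$j\geq1$. We first verify \eqref{eq:recursion} for this sequence. Fix $k\geq1$
with $a_k\neq0$ and let $i$ be the first index with $|w_i|=k$, so that
$A_i=\Lambda V'\ot\Lambda W_{\geq k}$.

Each $w\in W_k$ is a cycle of $A_i$, and thus lifts to a cycle
$\tilde w\in E_i$. The image of $\tilde w$ in $B$ is zero, so $\tilde w$ is a
boundary in $E$. By Lemma~\ref{lem:model}(iii) it belongs to
$\m_AE\cap E_i=\m_AE_i$. A product of $p$ such lifts is a boundary in $E_i$ by
Lemma~\ref{lem:vanish}. We conclude that $\Lambda^pW_k$ consists of boundaries
of $A_i$.

Let $J$ be the kernel of $A_i\to B$. Each quotient
$J^l/J^{l+1}=B\ot\Lambda^lW_{\geq k}$ is a minimal $B$-module. In particular,
$\Lambda^pW_k$ embeds into $H_{pk}(J^p/J^{p+1})$. Its image in
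$H(A_i/J^{p+1})$ is zero, so it is covered by the connecting homomorphism from
$H_{pk-\eps}(A_i/J^p)$. Using \eqref{eq:size} we get
\[
\binom{a_k}{p}\leq\dim\Lambda^pW_k\leq
\sum_{l=0}^{p-1}\dim\big(H(B)\ot\Lambda^lW\big)_{pk-\eps}.
\]
Since $a_k^p\leq p^p\max\{1,\binom{a_k}p\}$ and $H(B)$ is polynomially bounded,
\eqref{eq:recursion} follows.

By Lemma~\ref{lem:growth1} we may now assume that $W$, and hence $U$, is
polynomially bounded. The Hilbert series of $\Lambda U$ is dominated by
$\prod_j(1-t^j)^{-\dim U_j}$, which converges for $0<t<1$. So $\Lambda U$ does
not grow exponentially. Proposition~\ref{prop:modules}, applied to the minimal
module $E$ with homology $H(B)$, shows that $\Lambda U$ is polynomially bounded.

This forces the even part of $U$, and so the odd part of $W$, to be finite
dimensional. Moreover, if $r=\dim U_{\leq n}$, then $\Lambda U$ contains $2^r$
square-free monomials of degree at most $rn$. Thus $2^r\leq K(rn+1)^K$ for a
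constant $K$, whence $r=O(\log n)$.
\end{proof}

\section{Powers of sparse generators}
\label{sec:powers}

Counting cannot go further than Proposition~\ref{prop:sparse}. To handle the
sparse case we show that the powers of a sufficiently isolated even generator
survive in homology.

\begin{proposition}
\label{prop:powers}
Let $C=\Lambda V'\ot\Lambda W$ be a minimal algebra in which the ideal $J$
generated by $W$ is closed under $d$. Assume that $B:=C/J$ satisfies $H_n(B)=0$
for $n>N$, where $N\geq2$, and that $W$ is concentrated in even degrees
$\geq k$. Let $0\neq w\in W_k$, $e\geq1$ and $\nu:=\dim(\Lambda W)_{\leq ek}$. If
\begin{equation}
\label{eq:room}
(N+1)\nu<k-1,
\end{equation}
then the cycle $w^e$ is not a boundary in $C$.
\end{proposition}

\begin{proof}
Let $\Delta$ be the set of degrees $\leq ek$ in which $\Lambda W$ is non-zero.
Cut $\Delta$ into \emph{clusters} at all places where two consecutive elements
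differ by more than $N+1$. A cluster has diameter at most $(N+1)(\nu-1)$. If
$a\leq b$ belong to one cluster, $c\in\Delta$ and $b+c\leq ek$, then $a+c$ and
$b+c$ belong to one cluster, as one sees by translating the elements of
$\Delta$ between $a$ and $b$.

Fix a homogeneous basis of $W$ containing $w$. Every element of $C$ is uniquely
a sum $\sum x_\mu\mu$ over the monomials $\mu$ in this basis, with
$x_\mu\in\Lambda V'$. We say that it is \emph{supported} on a cluster $\Gamma$ if
only monomials with $|\mu|\in\Gamma$ occur. A basis element $w'$ of degree
$\leq ek$ is \emph{reduced} if $dw'$ is supported on the cluster of $|w'|$.

\begin{claim}
Let $n\in\Delta$ lie in the cluster $\Gamma$, and let $\xi\in C$ have degree
$n\pm1$. Suppose that all basis elements of $W$ which can occur in an element
of degree $|\xi|$ are reduced, and that $d\xi$ is supported on $\Gamma$. Then
$\xi-d\eta$ is supported on $\Gamma$ for some $\eta\in C$. If $\xi\in J$, one can
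take $\eta\in\m_CJ$.
\end{claim}

Monomials have even degree, so those occurring in degree $|\xi|$ satisfy
$|\mu|\leq n$. Consider first a term $x\mu$ of degree $|\xi|$ with
$|\mu|\in\Gamma$. By \eqref{eq:room},
\begin{equation}
\label{eq:small}
|x|\leq1+(N+1)(\nu-1)<k-1,
\end{equation}
so $dx$ does not involve $W$. The factors of $\mu$ are reduced, and the
monomials in the differential of a generator have smaller degree than that
generator. By the translation property of clusters, $d(x\mu)$ is thus supported
on $\Gamma$. Therefore, if $\xi'$ denotes the sum of the terms of $\xi$ with
$|\mu|\notin\Gamma$, then $d\xi'$ is supported on $\Gamma$ as well.

Order the monomials by increasing word length and, for a fixed length, by
decreasing degree, breaking ties arbitrarily. If $d_B$ denotes the differential
of $B=\Lambda V'$, then for all $x$ and $\mu$
\begin{equation}
\label{eq:leading}
d(x\mu)=(d_Bx)\mu+\text{terms involving later monomials}.
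\end{equation}
Suppose that $\xi'\neq0$ and let $x\mu$ be its first term. The coefficient of
$\mu$ in $d\xi'$ is $d_Bx$, so $d_Bx=0$. Since $|\mu|\leq n$ and
$|\mu|\notin\Gamma$, we have $|\mu|<n-N-1$, hence $|x|>N$. Thus $x=d_By$ for
some $y\in\Lambda V'$ of positive degree. Replace $\xi$ by $\xi-d(y\mu)$. By
\eqref{eq:leading}, this removes the term $x\mu$ and leaves the coefficients of
the earlier monomials unchanged; it does not change $d\xi$. After finitely many
such steps $\xi'=0$. If $\xi\in J$, then $\mu\neq1$ at each step, so that
$y\mu\in\m_CJ$. The claim is proved.

We now make all basis elements $w'$ of degree $\leq ek$ reduced, by induction on
the degree. An element of degree $|w'|+\eps$ involves only generators of $W$ of
degree less than $|w'|$; for $\eps=+1$ this uses $V'_1=0$. The claim thus
applies to $\xi=dw'\in J$ with $n=|w'|$, and we replace $w'$ by $w'-\eta$. As
$\eta\in\m_CJ$, this is a change of generators which preserves $J$. It does not
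affect the generators already treated. The element $w$ is left alone, because
$dw=0$.

Finally, suppose that $w^e=d\xi$. By the claim with $n=ek$, we may assume that
$\xi=\sum x_\mu\mu$ is supported on the cluster of $ek$. The coefficients $x_\mu$
have odd degree and satisfy \eqref{eq:small}. So both $x_\mu$ and $dx_\mu$ lie
in $\Lambda^{\geq1}V'$, and $d\xi$ belongs to the ideal generated by $V'$. This
ideal does not contain $w^e$.
\end{proof}

\section{Proof of Theorem~C}
\label{sec:C}

Let $A$ be homotopy nilpotent of order $p$ and write $B=\Lambda V'$. Choose $n_0$
such that $Q\varphi$ is surjective in degrees $\geq n_0$, and consider the
finitely generated dg subalgebra $P:=\Lambda V'_{<n_0}$ of $B$. We shall turn
$\varphi$ into a surjection in two different ways.

The first one is the composition $A\to B\to B':=B/(V'_{<n_0})$. By
Lemma~\ref{lem:model} applied to $B\to B'$, the algebra $B'$ is
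quasi-isomorphic to a minimal $B$-module $B\ot\Lambda U$ with $U$ finite
dimensional. So $H(B')$ is polynomially bounded by \eqref{eq:size}. On
indecomposables of degrees $\geq n_0$, the surjection $A\to B'$ agrees with
$Q\varphi$. Proposition~\ref{prop:sparse} shows that $\Ker Q\varphi$ either grows
exponentially or is sparse. We assume from now on that it is sparse and infinite
dimensional, and derive a contradiction.

The second surjection is $\psi:A\ot P\to B$, given by $\varphi$ and the inclusion
of $P$. Again $Q\psi=Q\varphi$ in degrees $\geq n_0$. In what follows, $W$, $w_i$,
$A_i$ and $E_i$ are the objects attached to $\psi$ in Section~\ref{sec:surj}. So
$W$ is sparse and infinite dimensional, and
\[
E_i=A\ot P\ot\Lambda(u_1,\ldots,u_{i-1})
\]
is a semifree $A$-module. The algebra $A\ot P$ need not be homotopy nilpotent,
but we have the following substitute.

\begin{lemma}
\label{lem:order}
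Put $c:=p+\dim V'_{<n_0}$. For all large $i$, the element $w_i^{i+c}$ is a
boundary in $A_i$.
\end{lemma}

\begin{proof}
As $W$ is sparse, $P\ot\Lambda U$ has only finitely many generators of even
degree. Let $T$ be the polynomial ring on these generators, and $I\subset E$ the
ideal generated by $\m_A$ and the odd generators of $P\ot\Lambda U$. Then
$E=T\oplus I$ as a graded space. For each $u_j$ of odd degree let $f_j\in T$ be
the component of $du_j$.

The ring $T$ is noetherian. Hence, for all large $i$, the generator $u_i$ is odd,
$T\subset E_i$, and $f_i=\sum r_jf_j$ for some homogeneous $r_j\in T$, the sum
running over the $j<i$ with $u_j$ odd. The element
\[
z:=du_i-d\Big(\sum r_ju_j\Big)
\]
is then a cycle in $I\cap E_i$ with $\pi_i(z)=w_i$. The ideal $I\cap E_i$ of $E_i$
is generated by $\m_A$ and by fewer than $i+\dim V'_{<n_0}$ elements of square
zero. So $z^{i+c}\in\m_A^pE_i$, and $z^{i+c}$ is a boundary by
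Lemma~\ref{lem:vanish}. It remains to apply $\pi_i$.
\end{proof}

Put $k_i:=|w_i|$. Sparseness gives a constant $K>0$ with $i\leq K\log k_i$ for
all large $i$. The sequence $\log k_i-i/2K$ therefore tends to infinity, and
there are infinitely many $i$ such that
\begin{equation}
\label{eq:record}
\log k_l-l/2K\geq\log k_i-i/2K\quad\text{for all }l\geq i.
\end{equation}
Take a large $i$ with this property and put $k:=k_i$, $e:=i+c$. The generators
$w_l$, $l\geq i$, have even degrees $\geq k$. By \eqref{eq:record}, at most
$2K\log e+1$ of them have degree $\leq ek$. The number $\nu$ of monomials of
degree $\leq ek$ in these generators thus satisfies
\[
\log\nu\leq(2K\log e+1)\log(e+1)=O\big((\log i)^2\big),
\]
whereas $\log k\geq i/K$. Choose $N\geq2$ with $H_{>N}(B)=0$. If $i$ is large
enough, \eqref{eq:room} holds, and Proposition~\ref{prop:powers} with $C=A_i$
says that $w_i^e$ is not a boundary in $A_i$. This contradicts
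Lemma~\ref{lem:order}, and Theorem~C is proved.

\part{The kernel}

In this part we prove Theorem~\ref{thm:lie} and combine it with Theorem~C to
obtain our results on spaces and rings.

\section{Lie algebras of finite depth and proof of Theorem~\ref{thm:lie}}
\label{sec:depth}

For a sequence $(a_n)_{n\geq0}$ with $a_0=1$ and an integer $p\geq1$, put
\begin{equation}
\label{eq:c}
c(D):=\sum_{j_1+\cdots+j_p\leq D}a_{j_1}\cdots a_{j_p},
\qquad q:=(p+1)^2.
\end{equation}

\begin{proposition}
\label{prop:depth}
Let $L$ be a graded Lie algebra of depth at most $p$, where $p\geq1$, and let
$a_n:=\dim L_n$ for $n\geq1$. There is an integer $b\geq0$ with the following
property. For each $k>b$ and each sequence $m_1,\ldots,m_q$ of positive even
integers, there is an index $s$ such that
\begin{equation}
\label{eq:depth}
\binom{\lfloor a_k/q\rfloor}{m_s}\leq c(D_s)\,c(D_s+km_s),\ \text{ where }\
D_s:=b+k(m_1+\cdots+m_{s-1}).
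\end{equation}
\end{proposition}

\begin{proof}
Let $(UL\ot C_*,\partial)$ be the Chevalley-Eilenberg resolution of $\kk$ by free
left modules, $C_j$ being the $j$th graded exterior power of $L$. The word
`degree' will refer to the internal degree coming from $L$. The part
$C_j^{\leq D}$ of degree at most $D$ has dimension at most $c(D)$ for $j\leq p$,
and the modules $UL\ot C_j^{\leq D}$ form a subcomplex.

The space $\Ext^j_{UL}(\kk,UL)$ is dual to the $j$th homology of
$(UL)^\vee\ot C_*$. So for some $j\leq p$ there is a cycle
$z_0\in(UL)^\vee\ot C_j$ which is not a boundary. Choose $b$ such that
$z_0\in\big((UL)_{\leq b}\big)^\vee\ot C_j^{\leq b}$. Suppose that
\eqref{eq:depth} fails for some $k>b$, some $m_1,\ldots,m_q$ and all $s$. We are
going to show that $z_0$ is a boundary.

Put $\bar U:=U(L/L_{>k})$, $G:=\bar U\ot C_*$ and
$G^{\leq D}:=\bar U\ot C_*^{\leq D}$. The homology
\[
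H_j(G)=\Tor_j^{UL}(\bar U,\kk)\cong\Tor_j^{UL_{>k}}(\kk,\kk)
\]
is a subquotient of $C_j$. For $j\leq p$ it therefore has dimension at most $c(D)$
in degrees $\leq D$. The subalgebra $\Lambda L_k$ of $\bar U$ is central in the
graded sense. Decompose $L_k=L^{(1)}\oplus\cdots\oplus L^{(q)}$ with
$\dim L^{(s)}\geq\lfloor a_k/q\rfloor$. Divide the indices $1,\ldots,q$ into $p+1$
consecutive blocks of length $p+1$, numbered from $0$ to $p$. Let $Z_i$ be the
sum of the $L^{(s)}$ over the $i$th block, and put $b_i:=D_{i(p+1)+1}$ for
$0\leq i\leq p+1$, so that $b_0=b$.

\vskip .5em
\noindent
{\it Step 1: homotopies.}
For each $0\leq i\leq p$ we construct a non-zero $g_i\in\Lambda Z_i$ of even degree
$b_{i+1}-b_i$, and $\bar U$-linear maps
$h_i:G_j^{\leq b_i}\to G_{j+1}^{\leq b_{i+1}}$, $0\leq j\leq p$, such that
\begin{equation}
\label{eq:homotopy}
\partial h_i+h_i\partial=g_i\quad\text{on }G_j^{\leq b_i},\ j\leq p.
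\end{equation}

We proceed by induction on $j$, starting with $g=1$. Put $s:=i(p+1)+j+1$. Suppose
that we have $g\in\Lambda Z_i$ and a map $h$, both of degree $D_s-b_i$, with
$\partial h+h\partial=g$ on $G_l^{\leq b_i}$ for $l<j$. For each element $x$ of a
homogeneous basis of $C_j^{\leq b_i}$, the chain $gx-h\partial x$ is a cycle of
degree at most $D_s$. Asking that $g'\in\Lambda^{m_s}L^{(s)}$ annihilate the
homology classes of all these cycles imposes at most $c(D_s)c(D_s+km_s)$ linear
conditions. Since \eqref{eq:depth} fails, there is a solution $g'\neq0$. It has
even degree and so is central. Replace $g$ and $h$ by $g'g$ and $g'h$. The new
cycles $gx-h\partial x$ are boundaries, which allows us to extend $h$
homogeneously to $G_j^{\leq b_i}$.

The final element $g_i$ is a product of non-zero elements in disjoint sets of
variables, so it is non-zero. The final map $h_i$ has degree $b_{i+1}-b_i$, so it
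takes values in $G^{\leq b_{i+1}}$.

\vskip .5em
\noindent
{\it Step 2: division.}
Let $O:=\bar U^\vee$, with the right action $(\phi a)(a'):=\phi(aa')$. Suppose that
$\phi\in O$ is killed by $Z_i$. We assert that $\phi=\phi'g_i$ for some $\phi'$
which is killed by every homogeneous element of
$\Lambda(\bigoplus_{l\neq i}Z_l)$ that kills $\phi$.

By the Poincar\'e-Birkhoff-Witt theorem, $\bar U=\Lambda Z_i\ot U'$ for a subspace
$U'$ stable under multiplication by all $Z_l$, $l\neq i$. The functional $\phi$
vanishes on $\Lambda^{\geq1}Z_i\ot U'$. Choose a functional $\lambda$ on
$\Lambda Z_i$, concentrated in degree $|g_i|$, with $\lambda(g_i)=1$. Then
$\phi'(a\ot a'):=\lambda(a)\phi(a')$ has the required properties.

\vskip .5em
\noindent
{\it Step 3: conclusion.}
The complex $O\ot_{\bar U}G=O\ot C_*$ is a subcomplex of $(UL)^\vee\ot C_*$. We say
that a chain is killed by a homogeneous element of $\Lambda L_k$ if all its
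coefficients in $O$ are. By centrality, $\partial$ and the maps $h_i$ preserve
this property. We prove the following statement by induction on $j\leq p$.

\begin{claim}
Let $z\in O\ot C_j^{\leq b}$ be a cycle killed by $Z_0,\ldots,Z_j$ and by
$g_{j+1},\ldots,g_p$. Then $z=\partial y$ for some
$y\in O\ot C_{j+1}^{\leq b_{j+1}}$ killed by $g_{j+1},\ldots,g_p$.
\end{claim}

By Step~2 we can write $z=g_jz'$, where $z'\in O\ot C_j^{\leq b}$ is killed by
$Z_0,\ldots,Z_{j-1}$ and by $g_{j+1},\ldots,g_p$. The cycle $\partial z'$ is killed
by the same elements, and also by $g_j$ because $\partial z=0$. By induction,
$\partial z'=\partial y'$ for some $y'\in O\ot C_j^{\leq b_j}$ killed by
$g_j,\ldots,g_p$; for $j=0$ we take $y':=0$. Now $z'-y'$ is a cycle in
$O\ot C_j^{\leq b_j}$, and \eqref{eq:homotopy} gives
\[
z=g_j(z'-y')=\partial h_j(z'-y').
\]
The claim thus holds with $y:=h_j(z'-y')$.

Since $k>b$, the coefficients of $z_0$ belong to $O$ and are killed by the whole
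of $L_k$. The claim shows that $z_0$ is a boundary, contrary to its choice.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lie}]
We use three known facts. An ideal in a graded Lie algebra of finite depth has
finite depth, and a solvable graded Lie algebra of finite depth is finite
dimensional; see \cite{FHJLT} or \cite[\S36]{FHT}. Furthermore, a non-solvable
graded Lie algebra of finite depth is not polynomially bounded. This is
contained in \cite[Theorem~5]{poly}, since polydepth does not exceed depth.

So an infinite dimensional ideal as in the theorem has finite depth and is not
polynomially bounded. It grows exponentially by Proposition~\ref{prop:depth} and
Lemma~\ref{lem:growth2}.
\end{proof}

\section{Proofs of Theorems~A and B}
\label{sec:proofs}

\begin{proof}[Proof of Theorem~A]
Let $f_*:L_X\to L_Y$ be the induced map of the homotopy Lie algebras, where
$L_X:=\pi_*(\Omega X)\ot\Q$. The exact sequence of the pair gives
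\[
\dim\pi_n(Y,X)\ot\Q=\dim(\Coker f_*)_{n-1}+\dim(\Ker f_*)_{n-2}.
\]
The depth of $L_X$ is at most the rational category of $X$ by
\cite[Theorem~A]{FHJLT}, and this category is finite because $H^*(X;\Q)$ is
finite dimensional. If the ideal $\Ker f_*$ is infinite dimensional, it grows
exponentially by Theorem~\ref{thm:lie} and we are done.

Otherwise, let $\varphi:A\to B$ represent $f$, where $A$ and $B$ are the minimal
models of $Y$ and $X$. Up to a shift, $Q\varphi$ is dual to $f_*$, so
$\Coker Q\varphi$ is finite dimensional. The algebra $A$ is homotopy nilpotent by
Lemma~\ref{lem:nilp}. By Theorem~C, the space $\Coker f_*$ is either finite
dimensional or grows exponentially.
\end{proof}

\begin{proof}[Proof of Theorem~B]
Andr\'e-Quillen homology localizes, so we may suppose that $R\to S$ is local and
$\mathfrak q$ is maximal. By \cite[Lemma~1.7]{Av99}, the spaces $\D_n(S|R;\kk)$,
$n\geq2$, do not change when $R\to S$ is replaced by the surjective part of a
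Cohen factorization of $R\to\widehat S$. We therefore assume that $R\to S$ is a
surjection of complete local rings with residue field $\kk$. Choose a surjection
$P\to R$ from a power series ring over $\kk$.

Take minimal models of $R$ and $S$ over $P$ as in \cite[\S3]{Av99}, lift $R\to S$
to a morphism between them, and apply $\kk\ot_P-$. We get a morphism
$\varphi:A\to B$ of minimal algebras with $\eps=-1$. Their homologies
$\Tor^P(\kk,R)$ and $\Tor^P(\kk,S)$ are finite dimensional, as $P$ is regular. In
particular, $A$ is homotopy nilpotent by Lemma~\ref{lem:nilp}.

We need two results of Quillen \cite{Quillen}, both valid in characteristic zero.
The first is that Andr\'e-Quillen homology can be computed from free dg algebra
resolutions. It identifies $Q\varphi$ with the natural map
$\D_*(R|P;\kk)\to\D_*(S|P;\kk)$. The Jacobi-Zariski sequence of $P\to R\to S$ then
gives
\[
\dim\D_n(S|R;\kk)=\dim(\Coker Q\varphi)_n+\dim(\Ker Q\varphi)_{n-1}.
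\]
The second is that $\D_*(\kk|S;\kk)$ is naturally dual to the homotopy Lie algebra
$\pi^*(S)$, whose enveloping algebra is $\Ext^*_S(\kk,\kk)$. Since
$\D_n(\kk|P;\kk)=0$ for $n\geq2$, one has
$\D_n(S|P;\kk)\cong\D_{n+1}(\kk|S;\kk)$ for $n\geq2$, and likewise for $R$. So, for
$n\geq2$, the space $(\Coker Q\varphi)_n$ is dual to the degree $n+1$ component of
the ideal $\Ker\big(\pi^*(S)\to\pi^*(R)\big)$.

The Lie algebra $\pi^*(S)$ has finite depth by \cite[Theorem~B]{FHJLT}.
Theorem~\ref{thm:lie} shows that $\Coker Q\varphi$ either grows exponentially or
is finite dimensional. In the latter case Theorem~C applies to $\varphi$ and
completes the proof.
\end{proof}

We end with the two examples promised in the Introduction. Both use the positive
Witt algebra $\mathfrak w$, with basis $e_1,e_2,\ldots$ and bracket
$[e_i,e_j]=(j-i)e_{i+j}$, graded by $|e_i|:=2i$. It is generated by $e_1$ and
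$e_2$, subject to two relations $r_1,r_2$ of degrees $10$ and $14$, see
\cite{Fuks}. The homotopy Lie algebra of $Y:=S^3\vee S^5$ is free on generators
$x,y$ of degrees $2$ and $4$. So $\mathfrak w\cong L_Y/\mathfrak r$, where
$\mathfrak r$ is the ideal generated by $r_1$ and $r_2$.

\begin{example}
The subalgebra $\mathfrak r$ of the free Lie algebra $L_Y$ is free. Representing
non-zero multiples of its free generators by maps of spheres, we obtain a wedge
of spheres $X$ of finite type and a map $X\to Y$ which identifies $L_X$ with
$\mathfrak r$. Then $\pi_n(Y,X)\ot\Q$ is one-dimensional for every odd $n\geq3$ and
zero otherwise, although both spaces have category one. In Theorem~A it is
therefore not enough to assume that $X$ has finite type and finite category.
\end{example}

\begin{example}
Let $X:=S^3\vee S^5\vee S^{11}\vee S^{15}$, and let $f:X\to Y\times Y$ represent
non-zero multiples of the elements $(x,x)$, $(y,y)$, $(r_1,0)$ and $(r_2,0)$ of
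$L_Y\times L_Y$. These elements generate the subalgebra of pairs $(a,a')$ with
$a-a'\in\mathfrak r$. Hence $\Coker f_*\cong\mathfrak w$ as a graded space. So the
cokernel alone need not satisfy the dichotomy for a map of finite complexes, and
the assumption on $\Coker Q\varphi$ in Theorem~C cannot be dropped. In accordance
with Theorem~A, it is the kernel of $f_*$ that grows exponentially here.
\end{example}

\appendix

\section{Two criteria for exponential growth}

In this appendix $(a_n)_{n\geq0}$ is a sequence of non-negative integers with
$a_0=1$. For a parameter $\frac12\leq t<1$, to be chosen in the course of each
proof, we put
\[
x_j:=a_jt^j\quad\text{and}\quad y(n):=\max_{0\leq j\leq n}x_j\geq1.
\]

\begin{lemma}
\label{lem:growth1}
Suppose that \eqref{eq:recursion} holds for some $p\geq2$, some $K$ and all
$k\geq1$. Then $(a_n)$ is either polynomially bounded or grows exponentially.
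\end{lemma}

\begin{proof}
We may assume that $K\geq1$ and that the sequence is not polynomially bounded.
Multiplying \eqref{eq:recursion} by $t^{pk}$ we get, with $K':=2^pK$,
\[
y(n)^p\leq K'n^K\,y(2pn)^{p-1},\quad n\geq1.
\]
Put $\delta:=1/(2p-2)$, and call $n$ \emph{good} if $n^\delta\geq2p$ and
$y(n)\geq(K'n^K)^2$. For a good $n$ the above inequality gives
\[
y(2pn)\geq y(n)^{1+\delta}\geq(2p)^{2K}y(n),
\]
so $2pn$ is good and $y(2pn)>y(n)$.

There is $n_0$ with $n_0^\delta\geq2p$ and $a_{n_0}>(K'n_0^K)^2$. Choose $t$ so close
to $1$ that $n_0$ is good. Then all $n_i:=(2p)^in_0$ are good, and the maximum
$y(n_{i+1})$ is attained at some $j$ with $n_i<j\leq n_{i+1}$. For this $j$ one has
$a_j\geq t^{-j}\geq t^{-n_i}$. If $n_{i+1}\leq n<n_{i+2}$, it follows that
$\sum_{j\leq n}a_j\geq t^{-n/(4p^2)}$.
\end{proof}

\begin{lemma}
\label{lem:growth2}
Let $p\geq1$ and let $c$, $q$ be as in \eqref{eq:c}. Suppose that $(a_n)$ satisfies
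the conclusion of Proposition~\ref{prop:depth}. Then it is either polynomially
bounded or grows exponentially.
\end{lemma}

\begin{proof}
Assume that the sequence is not polynomially bounded, and put $r:=q+2$. We first
show that there is $k_0>b$, independent of $t$, such that
\begin{equation}
\label{eq:jump}
k\geq k_0\ \text{ and }\ x_k\geq k^{2r}\quad\text{imply}\quad y(k^r)\geq x_k^r.
\end{equation}
Take $m_s:=(4k)^s$; by induction, $D_s\leq m_s$ for each $s$. Let $s$ be the index
in \eqref{eq:depth} and $m:=m_s$. For large $k$ one has
\[
2km\leq k^r,\quad 16qm\leq k^r\quad\text{and}\quad(2km+1)^{2p}\leq2^m.
\]
Since $a_k\geq k^{2r}$, the left hand side of \eqref{eq:depth} is at least
$\big(a_k/(2qm)\big)^m$. To estimate the right hand side use
$c(D)\leq(D+1)^pt^{-D}y(D)^p$, together with $D_s+km\leq2km$ and
$t^{-2D_s}\leq4^m$. The result is
\[
y(k^r)^{2p}\geq\Big(\frac{x_k}{16qm}\Big)^m\geq x_k^{m/2}\geq x_k^{2k},
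\]
which proves \eqref{eq:jump} once $k\geq pr$.

Next choose $k_1\geq k_0$ with $a_{k_1}>k_1^{2r}>\max_{j<k_0}a_j$, and fix $t$ so
close to $1$ that $x_{k_1}\geq k_1^{2r}$. Given $k_i$, let $k_{i+1}\leq k_i^r$ be an
index at which $y(k_i^r)$ is attained. By induction, \eqref{eq:jump} gives
$x_{k_{i+1}}\geq x_{k_i}^r\geq k_{i+1}^{2r}$; moreover $k_{i+1}\geq k_0$ by the choice
of $k_1$. The numbers $x_{k_i}$ tend to infinity, so we have
\[
k_i\to\infty,\qquad k_{i+1}\leq k_i^r,\qquad a_{k_i}\geq t^{-k_i}.
\]

It remains to fill the gaps between the $k_i$. Let $D$ be large and let $k:=k_i$,
where $i$ is the last index with $4qk_i\leq D$. Then $D<4qk^r$, so $k$ is large as
well. Let $m$ be the largest even integer not exceeding $D/(2qk)$. It satisfies
$D/(4qk)\leq m\leq2k^r$. The number $n:=\lfloor a_k/q\rfloor$ is at least $t^{-k/2}$,
and in particular $n\geq m^2$. Apply \eqref{eq:depth} with $m_1=\cdots=m_q=m$. As
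$D_s+km\leq b+qkm\leq D$, we obtain
\[
\Big(\sum_{j\leq D}a_j\Big)^{2p}\geq c(D)^2\geq\binom nm\geq n^{m/2}
\geq t^{-km/4}\geq t^{-D/(16q)}.
\]
So the sequence grows exponentially.
\end{proof}

\end{document}
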